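\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exem}[theo]{Example}
\newcommand{\Om}{\Omega}
\newcommand{\lam}{\lambda}
\newcommand{\lo}{\longrightarrow}
\newcommand{\cO}{\mathcal O}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}

\title{Openness of Hodge--Witt loci, upper semicontinuity of domino numbers
and Hodge numbers of lifts to characteristic $0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

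\begin{center}{\bf Abstract}\end{center}
We prove that the domino numbers of Illusie and Raynaud are upper semicontinuous
in every proper smooth family in characteristic $p>0$. In particular the
Hodge--Witt locus is open. We also prove that the Hodge--Witt numbers of a proper
smooth variety bound the Hodge polygon of each of its lifts to characteristic $0$.
It follows that the Hodge numbers of any lift of a Hodge--Witt variety are
determined by the slopes of Frobenius. We make no assumption on $p$, on the
dimension, on the ramification or on the torsion of crystalline cohomology.

\begin{center}{\bf Contents}\end{center}
\noindent\S\ref{sec:int}. Introduction\\
\S\ref{sec:gr}. Hodge--Witt numbers and the growth of lengths\\
\S\ref{sec:pc}. Perfect complexes over perfect prisms\\
\S\ref{sec:eq}. Specialization in equal characteristic\\
\S\ref{sec:mix}. Specialization in mixed characteristic\\
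\S\ref{sec:lif}. Lifts of Hodge--Witt varieties\\
\S\ref{sec:ex}. Examples

\section{Introduction}\label{sec:int}

Fix a prime number $p$ and a perfect field $k$ of characteristic $p$, and write
$W$ for $W(k)$. Let $X$ be a proper smooth scheme over $k$.

In \cite{Se} Serre has found that $H^j(X,W\cO_X)$ need not be finitely generated
over $W$. In \cite{IR} Illusie and Raynaud have described the infinitely generated
parts of all the groups $H^j(X,W\Om^i_X)$. These parts are the \emph{dominoes},
and their dimensions are the \emph{domino numbers} $T^{ij}(X)\in\Z_{\geq0}$.
One says that $X$ is \emph{Hodge--Witt} if all $H^j(X,W\Om^i_X)$ are finitely
generated. By [loc.~cit.] this holds if and only if all $T^{ij}(X)$ vanish.
Ordinary varieties and $K3$ surfaces of finite height are Hodge--Witt.
A supersingular $K3$ surface has $T^{02}=1$.

Let $\lam$ run over the slopes of $H^n_{\rm crys}(X/W)_{\Q}$, counted with
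multiplicity. For $i+j=n$, the \emph{slope numbers} and the
\emph{Hodge--Witt numbers} of $X$ (\cite{C1}, \cite{E}) are
\[
m^{ij}:=\sum_{\lam}\max\{0,1-|\lam-i|\},\qquad
h^{ij}_W:=m^{ij}+T^{ij}-2T^{i-1,j+1}+T^{i-2,j+2}.
\]
Since $h^{ij}_W$ can be negative, we compare weighted sums instead of polygons.
For an integer $r\geq1$, set
\begin{align*}
\nu^n_r(X)&:=\sum_{i<r}(r-i)\,m^{i,n-i}=\sum_{\lam<r}(r-\lam),\tag{1.0.1}\\
w^n_r(X)&:=\sum_{i<r}(r-i)\,h_W^{i,n-i}=\nu^n_r(X)+T^{r-1,n-r+1}(X).
\tag{1.0.2}\label{ali:w}
\end{align*}
For a proper smooth scheme or rigid space $Y$ over a field, set similarly
\[
e^n_r(Y):=\sum_{i<r}(r-i)\,h^{i,n-i}(Y),\qquad h^{ij}(Y):=\dim H^j(Y,\Om^i_Y).
\]
In each case the individual numbers are the second differences of the sums, and a
larger sum corresponds to a lower polygon.

The problem treated here is how these invariants vary in a family.
Let us recall what is known.

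The Hodge numbers are upper semicontinuous. The Newton polygon rises under
specialization; this is due to Grothendieck and Katz for $F$-crystals
(\cite{Kz}) and to Crew for arbitrary proper smooth families (\cite{C2}).
In \cite{I2} Illusie has shown that ordinarity is an open condition.
For the dominoes, an answer is available in two cases. For surfaces, Crew's formula
$\sum_j(-1)^jh^{ij}_W=\chi(X,\Om^i_X)$ (\cite{C1}) shows that the $h_W^{ij}$ are
locally constant. If crystalline cohomology is torsion free and the Hodge--de Rham
spectral sequence degenerates, then $h^{ij}_W=h^{ij}$ by Ekedahl (\cite{E}), and
these numbers are again locally constant. In both cases the variation of the
dominoes can be read from the Newton polygons.

In general this argument is not available, because the Hodge--Witt numbers can
jump (see (\ref{exem:eq})). To our knowledge it has not been known whether the
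$T^{ij}$ are semicontinuous, or even whether being Hodge--Witt is an open
condition. Our first main result answers both questions.

\begin{theo}[{\bf Specialization theorem I}]\label{theo:eq}
Let $S$ be an $\mathbb F_p$-scheme and let $X\lo S$ be a proper smooth morphism.
For $s\in S$, denote by $X_s$ the fiber over the perfect closure of the residue
field of $s$. Then:

$(1)$ The function $s\longmapsto w^n_r(X_s)$ is upper semicontinuous for all $n$
and $r$.

$(2)$ The function $s\longmapsto T^{ij}(X_s)$ is upper semicontinuous for all $i$
and $j$. If $s$ is a specialization of $\eta$, then
\[
T^{ij}(X_s)-T^{ij}(X_\eta)\;\geq\;
\nu^{i+j}_{i+1}(X_\eta)-\nu^{i+j}_{i+1}(X_s)\;\geq\;0 .
\]

$(3)$ The set of $s\in S$ such that $X_s$ is Hodge--Witt is open, and the slope
numbers are locally constant on it.
\end{theo}

Next we turn to mixed characteristic. Let $K$ be a complete discrete valuation
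field of characteristic $0$ with residue field $k$. Let $\fX$ be a proper smooth
formal scheme over $\cO_K$ with special fiber $X$ and rigid generic fiber $\fX_K$.
Ekedahl's inequality $h^{ij}_W\leq h^{ij}$ (\cite{E}) shows that $w^n_r(X)$ lies
between $\nu^n_r(X)$ and $e^n_r(X)$. By the crystalline comparison theorem and
semicontinuity, so does $e^n_r(\fX_K)$. Our second main result compares these two
intermediate numbers.

\begin{theo}[{\bf Specialization theorem II}]\label{theo:mix}
For all $n$ and $r$, we have $e^n_r(\fX_K)\leq w^n_r(X)$. Consequently
\begin{equation*}
0\;\leq\;\sum_{i<r}(r-i)\,h^{i,n-i}(\fX_K)-\sum_{\lam<r}(r-\lam)\;\leq\;
T^{r-1,n-r+1}(X).\tag{1.2.1}\label{ali:gap}
\end{equation*}
\end{theo}

Thus any gap, in the direction of an integral slope, between the Newton polygon of
$X$ and the Hodge polygon of a lift forces a domino in the same cohomological degree.

The special fiber does not determine the Hodge numbers of $\fX_K$ in general (see
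(\ref{exem:mix})). It does if $X$ is ordinary, by the work of Bloch and Kato
(\cite{BK}). In \cite{Ka} K.~Kato has studied the $p$-adic \'etale cohomology in the
case of Hodge--Witt reduction, for $p$ large with respect to the dimension.
In \cite{Li} Li has proved that $X$ determines the Hodge numbers under a lifting
hypothesis and a bound on the dimension and the ramification. Hansen and Li have
asked whether Hodge symmetry holds for $\fX_K$ when $X$ is projective (\cite{HL}),
and Petrov has given counterexamples (\cite{P}). From (\ref{theo:mix}) we obtain
the following, for every $p$ and every $K$.

\begin{coro}\label{coro:hw}
Assume that $T^{i,n-i}(X)=0$ for all $i$; for instance, $X$ may be Hodge--Witt. Then:

$(1)$ $h^{i,n-i}(\fX_K)=m^{i,n-i}(X)$ for all $i$. In particular these Hodge numbers
do not depend on the lift.

$(2)$ $h^{i,n-i}(\fX_K)=h^{n-i,i}(\fX_K)$ for all $i$.

$(3)$ The Galois representation $H^n_{\text{\rm\'et}}(\fX_{\overline K},\Q_p)$ has a
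filtration $0=V_0\subset V_1\subset\cdots\subset V_{n+1}$ with
$V_{i+1}/V_i\simeq V_p(G_i)^{\vee}(-i)$ for some $p$-divisible groups $G_i$ over
$\cO_K$.
\end{coro}

The two theorems have a common proof. The infinitely generated groups
$H^j(X,W\Om^i_X)$ do not behave well under base change, so we replace them by a
sequence of modules of finite length whose lengths grow with slope exactly
$w^n_r(X)$. Each member of the sequence is computed by a perfect complex which
exists over the whole base, and its length is the valuation of an ideal of minors.

Several ingredients are older. The quotients of the de Rham--Witt complex which we
use go back to Nygaard (\cite{Ny}). Passing to the limit over the iterates of
Frobenius is Katz's method for Newton polygons (\cite{Kz}). The index calculation in
\S\ref{sec:gr} is close to the calculations of Euler characteristics by Crew and
Milne (\cite{C1}, \cite{Mi}); we need it in each degree separately.

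The article is organized in the following way.

In \S\ref{sec:gr} we express $w^n_r(X)$ as a rate of growth.

In \S\ref{sec:pc} we construct the perfect complexes from the Nygaard filtration on
prismatic cohomology.

In \S\ref{sec:eq} and \S\ref{sec:mix} we prove (\ref{theo:eq}) and (\ref{theo:mix}),
respectively.

In \S\ref{sec:lif} we deduce (\ref{coro:hw}) and give an application to
quasi-$F$-split varieties.

In \S\ref{sec:ex} we show that the inequalities in both theorems can be strict, and
that the individual Hodge--Witt numbers are not semicontinuous.

\bigskip\noindent
{\bf Notations.} (1) We denote by $\sigma$ the Frobenius automorphism of $W$.
Twisting a $W$-module by a power of $\sigma$ does not change its length.

(2) We denote by $W\Om^{<r}_X$ the quotient of $W\Om^{\bullet}_X$ consisting of the
terms of degree $<r$.

(3) A function $g\colon S\lo\Z$ is upper semicontinuous if $\{s\mid g(s)<c\}$ is open
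for all $c$.

\medskip\noindent
{\bf Convention.} Tensor products of complexes are derived. The numbers $T^{ij}$
with $i<0$ or $j<0$ are $0$.

\section{Hodge--Witt numbers and the growth of lengths}\label{sec:gr}

Let $X$ be proper and smooth over $k$. Consider the slope spectral sequence
\begin{equation*}
E_1^{ij}=H^j(X,W\Om^i_X)\Longrightarrow H^{i+j}_{\rm crys}(X/W).
\tag{2.0.1}\label{ali:ss}
\end{equation*}
The operators on $W\Om^\bullet_X$ satisfy $FV=VF=p$, $FdV=d$ and $Vd=p\,dV$, and
$p$ and $V$ are injective on each $W\Om^i_X$. Set
\[
Z^{ij}_\infty:=\{x\in E_1^{ij}\mid dV^ax=0\text{ for all }a\geq0\},\qquad
D^{ij}:=E_1^{ij}/Z^{ij}_\infty .
\]
The submodule $Z^{ij}_\infty$ is denoted by $V^{-\infty}Z$ in \cite{IR}. It is stable
under $V$ and it contains $dE_1^{i-1,j}$. By definition
$T^{ij}(X)=\len(D^{ij}/VD^{ij})$. We use the following fundamental results.

\begin{theo}[{\bf \cite[II, \S\S2, 3]{I1}, \cite[II, \S\S2, 3]{IR}}]\label{theo:ir}
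$(1)$ The torsion submodule of $E_1^{ij}$ is killed by a power of $p$.

$(2)$ The spectral sequence {\rm(\ref{ali:ss})} degenerates at $E_1$ after tensoring
with $\Q$, and $(E_1^{ij}\otimes\Q,\,p^iF)$ is the part of $H^{i+j}_{\rm crys}(X/W)_\Q$
with slopes in $[i,i+1)$.

$(3)$ The $W$-modules $E_2^{ij}$ are finitely generated, and the numbers $T^{ij}(X)$
are finite.
\end{theo}

\begin{defi}
Let $H$ be a $W$-module with a $\sigma^{-1}$-linear endomorphism $U$. We say that
$H$ is \emph{of finite index} if $\Coker U$ and $\bigcup_m\Ker U^m$ have finite
length. In this case we set $\chi(H):=\len\Coker U-\len\Ker U$.
\end{defi}

\begin{lemm}\label{lemm:ind}
$(1)$ If $H$ is of finite index, then $\len\Coker U^m=m\chi(H)+\len\Ker U^m$.

$(2)$ Let $0\lo H'\lo H\lo H''\lo0$ be an exact sequence compatible with $U$.
If $H'$ and $H''$ are of finite index, then so is $H$, and
$\chi(H)=\chi(H')+\chi(H'')$. If $H$ is of finite index and one of $H'$, $H''$ has
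finite length, then the other is of finite index, and its index is $\chi(H)$.

$(3)$ If $H$ is finitely generated and $U$ is bijective on $H_\Q$, then $H$ is of
finite index, and $\chi(H)$ is the sum of the slopes of $U$ on $H_\Q$.
\end{lemm}
\begin{proof}
(1): The difference of the lengths of the cokernel and the kernel is additive under
composition.

(2): Apply the snake lemma to $U^m$ for all $m$, and note that a module of finite
length has index $0$.

(3): By (2) we may assume that $H$ is free. Then $U$ is injective, and
$\len\Coker U$ is the valuation of the determinant of a matrix of $U$.
\end{proof}

Fix $r\geq1$. Define an endomorphism $U$ of $W\Om^{<r}_X$ by
\[
U:=p^{r-1-i}V\quad\text{on }W\Om^i_X\quad(0\leq i<r).
\]
It is injective and $\sigma^{-1}$-linear. It commutes with the differential of
$W\Om^{<r}_X$ because $Vd=p\,dV$. For $m\geq1$, set
\[
\ell^n_{r,m}(X):=\len H^n(X,\,W\Om^{<r}_X/U^mW\Om^{<r}_X).
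\]

\begin{prop}\label{prop:gr}
The difference $\ell^n_{r,m}(X)-m\,w^n_r(X)$ is nonnegative and bounded as a function
of $m$. Consequently
\begin{equation*}
w^n_r(X)=\lim_{m\to\infty}\frac{\ell^n_{r,m}(X)}{m}
=\inf_{m\geq1}\frac{\ell^n_{r,m}(X)}{m}.\tag{2.4.1}\label{ali:inf}
\end{equation*}
\end{prop}
\begin{proof}
Set $H^n:=H^n(X,W\Om^{<r}_X)$. We claim that $H^n$ is of finite index and that
$\chi(H^n)=w^n_r(X)$ for every $n$. The claim suffices. Indeed, the long exact sequence
for $U^m$ and (\ref{lemm:ind}) (1) give
\[
\ell^n_{r,m}(X)=m\chi(H^n)+\len\Ker(U^m|H^n)+\len\Ker(U^m|H^{n+1}).
\]

Let ${}'E$ be the spectral sequence of the stupid filtration of $W\Om^{<r}_X$.
The operator $U$ acts on it. We have ${}'E_2^{ij}=0$ for $i\geq r$, and
\[
{}'E_2^{ij}=E_2^{ij}\quad(i\leq r-2),\qquad
{}'E_2^{r-1,j}=E_1^{r-1,j}/dE_1^{r-2,j}.
\]
On the part of $E_1^{ij}\otimes\Q$ where $p^iF$ has slope $\lam$, the operator $V$ has
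slope $i+1-\lam$. Hence $U$ has slope $r-\lam$ there. Let $s^{ij}$ be the sum of
$r-\lam$ over the slopes $\lam\in[i,i+1)$ of $H^{i+j}_{\rm crys}(X/W)_\Q$.

For $i\leq r-2$, the module ${}'E_2^{ij}$ is of finite index and has index $s^{ij}$,
by (\ref{theo:ir}) and (\ref{lemm:ind}) (3).

For $i=r-1$ we have $U=V$. Consider the exact sequence
\[
0\lo Z^{ij}_\infty/dE_1^{i-1,j}\lo{}'E_2^{ij}\lo D^{ij}\lo0 .
\]
The first term is contained in $E_2^{ij}$, so it is finitely generated. By
(\ref{theo:ir}) (1) and (2), one power of $p$ kills $dV^ax$ for all $a$ and all
$x\in E_1^{ij}$. Hence $D^{ij}$ is torsion, and the first term becomes
$E_1^{ij}\otimes\Q$ after tensoring with $\Q$. Its index is therefore $s^{ij}$.
The operator $V$ is injective on $D^{ij}$. Indeed, if $Vx\in Z^{ij}_\infty$, then
$dV^ax=0$ for $a\geq1$, and also $dx=FdVx=0$. Hence $D^{ij}$ is of finite index and has
index $T^{ij}(X)$. Thus ${}'E_2^{r-1,j}$ is of finite index and has index
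$s^{r-1,j}+T^{r-1,j}(X)$.

The natural morphism from (\ref{ali:ss}) to ${}'E$ is surjective on the $E_1$-terms.
Hence all differentials of ${}'E$ vanish after tensoring with $\Q$. A nonzero
differential $d_a$ with $a\geq2$ starts from a column $i\leq r-3$, so its source is
finitely generated. Its image therefore has finite length. By (\ref{lemm:ind}) (2),
${}'E_\infty^{ij}$ is of finite index and has the same index as ${}'E_2^{ij}$.
Using (\ref{lemm:ind}) (2) once more, we see that $H^n$ is of finite index and that
\[
\chi(H^n)=\sum_{i<r}s^{i,n-i}+T^{r-1,n-r+1}(X)=w^n_r(X).\qedhere
\]
\end{proof}

\begin{rema}
For $r=1$ the formula reads $h_W^{0n}(X)=\lim_m m^{-1}\len H^n(X,W_m\cO_X)$.
\end{rema}

\section{Perfect complexes over perfect prisms}\label{sec:pc}

In this section $(A,\xi)$ is a perfect prism with a chosen generator of its ideal,
of one of the following two kinds.

(a) $A=W(R)$ for a perfect $\mathbb F_p$-algebra $R$, and $\xi=p$.

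(b) $A=A_{\rm inf}=W(\cO_{\mathbb C}^\flat)$, where $\mathbb C$ is the completion of
$\overline K$, and $\xi=p-[p^\flat]$. Here $A/\xi=\cO_{\mathbb C}$.

\noindent
Denote by $\varphi$ the Frobenius automorphism of $A$. Let $\fX$ be a proper smooth
$p$-adic formal scheme over $A/\xi$. Let $\Delta$ be the prismatic complex of $\fX/A$ and
set $\overline\Delta:=\Delta\otimes_AA/\xi$. We trivialize the Breuil--Kisin twists by
means of $\xi$. Set
\[
C:=\RG(\fX,\Delta),\qquad G^r:=\RG(\fX,\tau_{\leq r}\overline\Delta).
\]
Let $N^r$ $(r\geq0)$ be the complex of derived global sections of the $r$-th step of the
Nygaard filtration on $\varphi^*\Delta$. Thus $N^0=\varphi^*C$. We recall what we need.

\begin{theo}[{\bf \cite[(1.8), (1.16)]{BS}, \cite[\S\S5.1--5.3]{BL},
\cite[\S8.1]{BMS2}}]\label{theo:pr}
$(1)$ The complex $C$ is perfect, and $\mathcal H^i(\overline\Delta)\simeq\Om^i_{\fX}$,
the sheaf of $i$-forms relative to $A/\xi$.

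$(2)$ Frobenius divided by $\xi^r$ defines $A$-linear morphisms
$\varphi_r\colon N^r\lo C$, which are isomorphisms for $r\gg0$. They fit into morphisms
of distinguished triangles
\begin{equation*}
\begin{CD}
N^{r+1}@>>>N^r@>>>G^r\\
@V{\varphi_{r+1}}VV @V{\varphi_r}VV @VVV\\
C@>{\xi}>>C@>>>C\otimes_AA/\xi,
\end{CD}\tag{3.1.1}\label{cd:ny}
\end{equation*}
where the right vertical morphism is induced by
$\tau_{\leq r}\overline\Delta\lo\overline\Delta$.

$(3)$ These data commute with base change of $(A,\xi)$.

$(4)$ If $A=W$ and $\fX=X$, then $N^r=\RG(X,\mathcal N^r)$. Here
$\mathcal N^r\subset W\Om^\bullet_X$ is the subcomplex whose term of degree $i$ is
$p^{r-1-i}VW\Om^i_X$ for $i<r$ and $W\Om^i_X$ for $i\geq r$. The morphism $\varphi_r$ is
induced by the $\sigma$-linear morphism $\mathcal N^r\lo W\Om^\bullet_X$ which is
$p^{i-r}F$ in degree $i$.
\end{theo}

By (1), each $G^r$ is a perfect complex over $A/\xi$, hence over $A$. By (2), each $N^r$
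is then a perfect complex over $A$. Let $\iota\colon N^r\lo\varphi^*C$ be the canonical
morphism.

\begin{defi}
For $r,m\geq1$, let $P_{r,m}(\fX/A)$ be the mapping cone of
\[
\bigoplus_{b=0}^{m-1}\varphi^{b*}N^r\lo\bigoplus_{b=0}^{m-1}\varphi^{(b+1)*}C,\qquad
(x_b)_b\longmapsto(\iota(x_b)-\varphi_r(x_{b+1}))_b,
\]
where $x_m:=0$.
\end{defi}

To form the cone, we represent $N^r$ and $C$ by bounded complexes of finite projective
$A$-modules, and $\iota$ and $\varphi_r$ by morphisms of complexes. The result is a perfect
complex. Up to isomorphism in the derived category it is independent of the choices, and it
commutes with base change by (\ref{theo:pr}) (3).

\begin{prop}\label{prop:p}
$(1)$ The complex $P_{r,m}(\fX/A)$ has a finite filtration whose graded pieces are
$\varphi^{b*}P_{r,1}(\fX/A)$ $(0\leq b<m)$. It becomes acyclic after inverting
$\xi\varphi(\xi)\cdots\varphi^{m-1}(\xi)$.

$(2)$ If $A=W$ and $\fX=X$, then $\len H^n(P_{r,m}(X/W))=\ell^n_{r,m}(X)$.
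\end{prop}
\begin{proof}
(1): The morphism defining $P_{r,m}$ is triangular, with diagonal entries
$\varphi^{b*}\iota$. This gives the filtration. The complex $P_{r,1}$ is the cone of
$\iota$, so it is a successive extension of $G^0,\ldots,G^{r-1}$. These become acyclic
after inverting $\xi$.

(2): By (\ref{theo:pr}) (4), $P_{r,m}$ is the complex of derived global sections of the
cone of a morphism of complexes of sheaves
\[
\delta\colon(\mathcal N^r)^{\oplus m}\lo(W\Om^\bullet_X)^{\oplus m}.
\]
We suppress the twists by powers of $\sigma$, which make all the maps below $W$-linear.

In degree $i\geq r$, we have $\delta((x_b)_b)=(x_b-p^{i-r}Fx_{b+1})_b$. This map is
triangular with identities on the diagonal, so it is bijective.

In degree $i<r$, we can write $x_b=Uz_b$ with a unique $z_b\in W\Om^i_X$. Then
$p^{i-r}Fx_b=z_b$, and hence
\[
\delta((x_b)_b)=(Uz_b-z_{b+1})_b\qquad(z_m=0).
\]
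Set $\pi((y_b)_b):=\sum_bU^{m-1-b}y_b$. This defines a surjective morphism of complexes
$\pi\colon(W\Om^\bullet_X)^{\oplus m}\lo W\Om^{<r}_X$, and $\pi\delta((x_b)_b)=U^mz_0$.
If $\delta((x_b)_b)=0$, then $z_0=0$, and successively all $z_b$ vanish. Conversely, assume
that $\pi((y_b)_b)=U^mz_0$ for a local section $z_0$. Define $z_{b+1}:=Uz_b-y_b$
inductively. Then $z_m=U^mz_0-\pi((y_b)_b)=0$, so $(y_b)_b$ lies in the image of $\delta$.

Thus $\delta$ is injective, and $\pi$ identifies its cokernel with
$W\Om^{<r}_X/U^mW\Om^{<r}_X$.
\end{proof}

The next elementary lemma allows us to treat one cohomological degree at a time.

\begin{lemm}\label{lemm:fit}
Let $\Lambda$ be a ring and let $a\in\Lambda$ be a non-nilpotent element. Let $P$ be a
bounded complex of finite free $\Lambda$-modules such that $P[1/a]$ is acyclic. For each
$n$ there is a finitely generated ideal $J\subset\Lambda$ with the following property.
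For every homomorphism $\Lambda\lo B$ to a discrete valuation ring which does not kill $a$,
\[
\len_BH^n(P\otimes_\Lambda B)=\len_B(B/JB).
\]
\end{lemm}
\begin{proof}
Set $\rho:=\sum_{i<n}(-1)^{n-1-i}\operatorname{rank}P^i$. Let $J$ be generated by the
minors of size $\rho$ of $d^{n-1}\colon P^{n-1}\lo P^n$. The complex $P$ is exact over the
fraction field of $B$. Hence $d^{n-1}\otimes B$ has rank $\rho$, and $H^n(P\otimes B)$ is
the torsion submodule of its cokernel. The formula follows from the theory of elementary
divisors.
\end{proof}

\section{Specialization in equal characteristic}\label{sec:eq}

Let $X\lo S$ be as in (\ref{theo:eq}).

\begin{prop}\label{prop:usc}
The function $s\longmapsto\ell^n_{r,m}(X_s)$ is upper semicontinuous.
\end{prop}
\begin{proof}
Passing to the perfection does not change the topological space of $S$. Hence we may assume
that $S=\operatorname{Spec}R$ with $R$ perfect. A finite projective $W(R)$-module is free if
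its reduction modulo $p$ is free. So, after shrinking $S$, we may assume that
$P_{r,m}(X/W(R))$ is a bounded complex of finite free modules.

By (\ref{prop:p}) (1), we can apply (\ref{lemm:fit}) with $a=p$. Let $f_1,\ldots,f_t$
generate the resulting ideal. By base change and (\ref{prop:p}) (2), $\ell^n_{r,m}(X_s)$ is
the least valuation of the images of $f_1,\ldots,f_t$ in $W(k(s))$. Therefore, for an
integer $c\geq0$, we have $\ell^n_{r,m}(X_s)\geq c$ if and only if the first $c$ Witt
components of all the $f_j$ vanish at $s$. This is a closed condition.
\end{proof}

We also need the following known result.

\begin{theo}[{\bf \cite{C2}, cf.~\cite[(2.3.1)]{Kz}}]\label{theo:crew}
The rank of $H^n_{\rm crys}(X_s)$ is locally constant on $S$. The set of points $s$ at which
its Newton polygon lies on or above a given polygon is closed.
\end{theo}

\noindent
For a general $S$, this reduces to the case of a base of finite type over $\mathbb F_p$,
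because $X\lo S$ is locally pulled back from such a base.

\begin{proof}[Proof of {\rm(\ref{theo:eq})}]
(1): By (\ref{ali:inf}),
\[
\{s\mid w^n_r(X_s)<c\}=\bigcup_{m\geq1}\{s\mid\ell^n_{r,m}(X_s)<mc\}.
\]
The right hand side is open by (\ref{prop:usc}).

(2): We have $\nu^n_r(X_s)\leq c$ if and only if the Newton polygon of $H^n_{\rm crys}(X_s)$
lies on or above the line $y=rx-c$. By (\ref{theo:crew}), $-\nu^n_r$ is therefore upper
semicontinuous. By (\ref{ali:w}), $T^{ij}=w^{i+j}_{i+1}-\nu^{i+j}_{i+1}$. Both assertions now
follow from (1).

(3): Locally on $S$, only finitely many of the functions $T^{ij}$ can be nonzero. Hence their
common zero locus is open by (2). On this locus $\nu^n_r=w^n_r$. This integer valued function
and its negative are both upper semicontinuous there, so it is locally constant. The same
holds for its second differences $m^{ij}$.
\end{proof}

\section{Specialization in mixed characteristic}\label{sec:mix}

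Let $\fX/\cO_K$ and $X$ be as in (\ref{theo:mix}). We apply \S\ref{sec:pc} in case (b) to
$\fX_{\cO_{\mathbb C}}$, and we write $P_{r,m}$ for $P_{r,m}(\fX_{\cO_{\mathbb C}}/A)$.
Let $B:=B^+_{\rm dR}$ be the $\xi$-adic completion of $A[1/p]$. It is a discrete valuation
ring with uniformizer $\xi$ and residue field $\mathbb C$. We indicate base change along the
natural map $A\lo B$ by a subscript $B$. Set $h^{ij}:=h^{ij}(\fX_K)$.

\begin{theo}[{\bf \cite[(1.7), (1.8), (14.3)]{BMS1}, \cite[(17.2)]{BS}}]\label{theo:bms}
The $A[1/p]$-module $H^n(C)[1/p]$ is free of rank $\sum_{i+j=n}h^{ij}$ for every $n$.
\end{theo}

\begin{lemm}\label{lemm:gen}
$\len_BH^n((P_{r,1})_B)=e^n_r(\fX_K)$.
\end{lemm}
\begin{proof}
By (\ref{theo:bms}), the modules $H^n(C_B)$ are free, and $H^n(C_B\otimes_BB/\xi)$ has
dimension $\sum_{i+j=n}h^{ij}$ over $\mathbb C$. In view of (\ref{theo:pr}) (1), the spectral
sequence of the canonical filtration of $\overline\Delta$ therefore degenerates after
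inverting $p$. Hence $H^n(G^i_B)$ injects into $H^n(C_B\otimes_BB/\xi)$ and has dimension
$\sum_{a\leq i}h^{a,n-a}$.

We show by descending induction on $i$ that $\varphi_i\colon H^n(N^i_B)\lo H^n(C_B)$ is
injective for all $n$. For $i\gg0$ it is an isomorphism. Assume the assertion for $i+1$. Then
all $H^n(N^{i+1}_B)$ are torsion free, so the connecting maps from the torsion modules
$H^{n-1}(G^i_B)$ vanish. Thus (\ref{cd:ny}) gives a commutative diagram with exact rows
\[
\begin{CD}
0@>>>H^n(N^{i+1}_B)@>>>H^n(N^i_B)@>>>H^n(G^i_B)@>>>0\\
@. @VVV @VVV @VVV\\
0@>>>H^n(C_B)@>{\xi}>>H^n(C_B)@>>>H^n(C_B\otimes_BB/\xi)@>>>0.
\end{CD}
\]
The outer vertical maps are injective, so the middle one is injective. This completes the
induction.

The upper rows now show that $H^n(N^r_B)\lo H^n(N^0_B)$ is injective for all $n$. Its cokernel
is thus $H^n((P_{r,1})_B)$, and it has length
\[
\sum_{i=0}^{r-1}\sum_{a\leq i}h^{a,n-a}=\sum_{a<r}(r-a)h^{a,n-a}.\qedhere
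\]
\end{proof}

The complex $P_{r,m}$ is supported on $m$ different divisors of $\operatorname{Spec}A$, and all
of them pass through the crystalline point. This gives the following estimate.

\begin{prop}\label{prop:low}
$\ell^n_{r,m}(X)\geq m\,e^n_r(\fX_K)$ for all $m\geq1$.
\end{prop}
\begin{proof}
Set $e:=e^n_r(\fX_K)$ and $\xi_b:=\varphi^b(\xi)$ for $b\in\Z$. For $b\neq0$, the image of
$\xi_b$ in $A/\xi=\cO_{\mathbb C}$ is the difference of two elements of valuations $1$ and
$p^b$, so it is nonzero. Hence $\xi_b$ is a unit of $B$ for $b\neq0$. It also follows that the
$\xi_b$ are pairwise non-associated prime elements of the domain $A$.

The ring $A$ is local, so $P_{r,m}$ is a bounded complex of finite free modules. By
(\ref{prop:p}) (1), we can apply (\ref{lemm:fit}) with $a=\xi_0\cdots\xi_{m-1}$. Let
$J\subset A$ be the resulting ideal.

Fix $b$ with $0\leq b<m$, and take the base change of $P_{r,m}$ along the composite
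$A\overset{\varphi^{-b}}{\lo}A\lo B$. This map sends $\xi_{b'}$ to a unit for $b'\neq b$, so the
graded pieces $\varphi^{b'*}P_{r,1}$ with $b'\neq b$ become acyclic. The piece
$\varphi^{b*}P_{r,1}$ becomes $(P_{r,1})_B$. By (\ref{lemm:fit}) and (\ref{lemm:gen}),
\[
\varphi^{-b}(J)\subset A\cap\xi^eB=\xi^eA .
\]
The last equality holds because $A/\xi\lo B/\xi$ is injective.

Thus every element of $J$ is divisible by $\xi_b^e$ for $0\leq b<m$. Since the $\xi_b$ are
non-associated prime elements,
\begin{equation*}
J\subset(\xi_0\xi_1\cdots\xi_{m-1})^eA.\tag{5.3.1}\label{ali:div}
\end{equation*}

The natural map $A\lo W(\overline k)$ sends every $\xi_b$ to $p$. By (\ref{ali:div}),
$JW(\overline k)\subset p^{me}W(\overline k)$. On the other hand, by (\ref{theo:pr}) (3),
\[
P_{r,m}\otimes_AW(\overline k)\simeq P_{r,m}(X_{\overline k}/W(\overline k))
\simeq P_{r,m}(X/W)\otimes_WW(\overline k).
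\]
By (\ref{prop:p}) (2) and (\ref{lemm:fit}), we conclude that
$\ell^n_{r,m}(X)=\len\bigl(W(\overline k)/JW(\overline k)\bigr)\geq me$.
\end{proof}

\begin{proof}[Proof of {\rm(\ref{theo:mix})}]
Divide the inequality in (\ref{prop:low}) by $m$ and use (\ref{ali:inf}). This gives
$e^n_r(\fX_K)\leq w^n_r(X)$, which is the second inequality in (\ref{ali:gap}) by
(\ref{ali:w}).

The first inequality is well known. We recall the argument, because we shall need the case of
equality. By \cite[(1.1)]{BMS1}, $H^n_{\text{\'et}}(\fX_{\overline K},\Q_p)$ is crystalline.
Its filtered $\varphi$-module is $D:=H^n_{\rm crys}(X/W)_\Q$, and $i$ occurs as a jump of the
filtration with multiplicity $h^{i,n-i}$. In particular $D$ is weakly admissible.

Let $D_r\subset D$ be the part with slopes $<r$, endowed with the induced filtration. Its jumps
form a sub-multiset of the jumps of $D$. By weak admissibility, their sum is at most the sum of
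the slopes of $D_r$. Hence
\begin{equation*}
\nu^n_r(X)\;\leq\sum_{i\text{ a jump of }D_r}(r-i)\;\leq\;e^n_r(\fX_K).
\tag{5.3.2}\label{ali:wa}
\end{equation*}
This proves the first inequality.
\end{proof}

\section{Lifts of Hodge--Witt varieties}\label{sec:lif}

We keep the notation of \S\ref{sec:mix}.

\begin{proof}[Proof of {\rm(\ref{coro:hw})}]
(1): By (\ref{ali:gap}), $e^n_r(\fX_K)=\nu^n_r(X)$ for all $r\geq1$. Take second differences in
$r$.

(2): The slopes of $H^n_{\rm crys}(X/W)_\Q$ are stable under $\lam\longmapsto n-\lam$. For
projective $X$ this follows from the hard Lefschetz theorem and Poincar\'e duality, and for
proper $X$ it is a theorem of Suh (\cite{Su}). Hence $m^{i,n-i}=m^{n-i,i}$, and (2) follows from
(1).

(3): Both inequalities in (\ref{ali:wa}) are equalities for all $r\geq1$. The first equality says
that $D_r$ is weakly admissible. By \cite{CF}, $D_r$ corresponds to a subrepresentation $V_r$.
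The second equality says that all jumps of $D_r$ are $\leq r$, and that they include all the jumps
$<r$ of $D$. Set $D_0:=0$. Then the jumps of $D_{i+1}/D_i$ lie in $\{i,i+1\}$. Hence
$(V_{i+1}/V_i)(i)$ is a crystalline representation whose filtered module has jumps in $\{0,1\}$.
By Kisin's theorem (\cite[(2.2.6)]{Ki}), every such representation is dual to the rational Tate
module of a $p$-divisible group over $\cO_K$.
\end{proof}

The case $r=1$ of (\ref{theo:mix}) only involves Witt vector cohomology.

\begin{coro}\label{coro:qfs}
Assume that $H^n(X,W\cO_X)$ is finitely generated over $W$. Then
\[
\dim_KH^n(\fX_K,\cO)=\sum_{\lam<1}(1-\lam).
\]
In particular $H^n(\fX_K,\cO)=0$ if and only if $H^n(X,W\cO_X)_\Q=0$.
\end{coro}
\begin{proof}
We saw in the proof of (\ref{prop:gr}) that $D^{0n}$ is torsion and that $V$ is injective on it.
By the assumption $D^{0n}$ has finite length, so $V$ is bijective on it. Hence $T^{0n}(X)=0$.
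Apply (\ref{ali:gap}) with $r=1$, and (\ref{theo:ir}) (2).
\end{proof}

\begin{rema}
In \cite{Na} Nakkajima has proved that $H^n(X,W\cO_X)$ is finitely generated for all $n$ if $X$ is
quasi-$F$-split. Hence (\ref{coro:qfs}) computes the cohomology of the structure sheaf of every
lift of a proper smooth quasi-$F$-split variety.
\end{rema}

\section{Examples}\label{sec:ex}

Assume that $k$ is algebraically closed. Both examples use the Godeaux--Serre construction
(\cite{Se}, \cite{Ra}): for a finite group $G$, there exist smooth complete intersections of any
given positive dimension, over $k$ and over $\cO_K$, on which $G$ acts freely.

\begin{exem}\label{exem:eq}
The Hodge--Witt numbers are not locally constant, for any $p$.

Let $E\lo S$ be an elliptic curve over a smooth connected curve over $k$, with ordinary generic
fiber and with a supersingular fiber. Set $Z:=E\times_SE$. Let $Y$ be a smooth complete
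intersection over $k$ of dimension $\geq4$ with a free action of $G:=\Z/p$. Set
$X:=Z\times_k(Y/G)$.

Fix $s\in S$ and set $M_m:=\RG(Z_s,W_m\cO)$. The cone of $M_m\lo\RG(Z_s\times Y,W_m\cO)$ has
cohomology only in degrees $\geq4$. For $m=1$ this follows from the K\"unneth formula, and in
general by induction on $m$. By descent along $Y\lo Y/G$, we obtain
\[
H^3(X_s,W_m\cO)=H^3(\RG(G,\Z)\otimes M_m),\qquad
\RG(G,\Z)\simeq\Z\oplus\bigoplus_{a\geq1}(\Z/p)[-2a].
\]
Since $H^3(M_m)=0$, the length of this group is
\[
\len H^2(M_m)[p]+\len H^1(M_m)/p+\len H^0(M_m)[p].
\]

By \cite[II (7.1)]{I1}, $H^1(Z_s,W\cO)$ is free of finite rank, and $H^2(Z_s,W\cO)$ is free of rank
one if $E_s$ is ordinary and is isomorphic to $k[[V]]$ if $E_s$ is supersingular. In both cases $V$
is injective on all the groups $H^j(Z_s,W\cO)$, so $H^j(M_m)=H^j(Z_s,W\cO)/V^m$. Thus the last two
terms above are bounded in $m$. The first term is $1$ in the ordinary case and $m$ in the
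supersingular case.

By (\ref{prop:gr}), $h^{03}_W(X_s)$ is $0$ at the ordinary points and $1$ at the supersingular
points. The sum $\sum_ih^{i,3-i}_W$ is the third Betti number, which is constant. Hence some other
$h_W^{i,3-i}$ decreases at the supersingular points. So (\ref{theo:eq}) (1) does not hold for the
individual Hodge--Witt numbers.
\end{exem}

\begin{exem}\label{exem:mix}
The hypothesis of (\ref{coro:hw}) cannot be omitted.

Let $p=3$. For a suitable $K$, there is an elliptic curve $E$ over $\cO_K$ with an automorphism
$\omega$ of order $3$. The automorphism group of its special fiber is the nonabelian group
$\Z/3\rtimes\Z/4$, in which $\omega$ and $\omega^{-1}$ are conjugate. Let $Y$ be a smooth complete
intersection over $\cO_K$ of relative dimension $\geq3$ with a free action of $G:=\Z/3$. Let a
generator of $G$ act on $E\times E$ by $(\omega,\omega^{\pm1})$, and set
\[
\fX^{\pm}:=(E\times E\times Y)/G .
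\]
The special fibers of $\fX^+$ and $\fX^-$ are isomorphic; call them $X$. On the generic fibers we
have $H^2(\fX^\pm_K,\cO)=H^2(E_K\times E_K,\cO)^G$. Therefore $h^{02}(\fX_K^+)=0$ and
$h^{02}(\fX^-_K)=1$.

Applying (\ref{theo:mix}) to $\fX^-$, we obtain $w^2_1(X)\geq1$. Hence the inequality
$e^2_1(\fX^+_K)\leq w^2_1(X)$ is strict.
\end{exem}

\end{document}
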